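\documentclass[a4paper,10pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{definition}{Definition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{example}[definition]{Example}
\newtheorem{remark}[definition]{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Gam}{\mathrm{Gamma}}
\newcommand{\tr}{\operatorname{tr}}

\title{Bidiagonal models and edge limits for the singular values\\ of products of random matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The singular values of one Gaussian matrix are those of a bidiagonal matrix with independent entries, and much of the theory of $\beta$-ensembles rests on this fact. We extend it to products. The squared singular values of a product of $M$ real, complex, or quaternion Gaussian matrices are distributed exactly as the eigenvalues of a product of $M+1$ independent bidiagonal matrices with Gamma entries. The model has $(M+1)n-1$ random entries and exists for every $\beta>0$. A version with Beta entries covers truncated Haar matrices under a condition on the dimensions.

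The proof treats the model as a product eigenvalue problem. We chase a shifted step through the factors, compute its effect on their probability density, and then shrink the problem by rank-one steps.

As an application we obtain, for every $\beta>0$, the limit law of the largest singular values when the number of factors is proportional to their size. This includes the real case. The limit points are the reciprocal zeros of an explicit entire function of one Brownian motion.\\[6pt]
\textbf{Keywords}: products of random matrices, product eigenvalue problem, bidiagonal model, $\beta$-ensembles, Jack polynomials\\
\textbf{MSC class}: 60B20, 15B52, 65F15
\end{abstract}

\section{Introduction}

This paper concerns the singular values of a product of independent random matrices,
\begin{equation}\label{eq:Y}
Y=G_M\cdots G_1,\qquad G_j\in\mathbb F^{\,n_j\times n_{j-1}},\qquad n=n_0\le n_1,\dots,n_M .
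\end{equation}
Here $\mathbb F$ is $\mathbb R$, $\mathbb C$, or $\mathbb H$, of real dimension $\beta=1,2,4$, and throughout $\theta=\beta/2$. The factors are Gaussian matrices or truncations of Haar matrices. Such products model transport in disordered media \cite{Be97} and the Jacobians of deep neural networks \cite{HN20}.

Two special cases have sparse descriptions. For $n=1$ and Gaussian factors, $Y^*Y$ is a product of $M$ independent Gamma variables. For $M=1$, bidiagonalization leaves $2n-1$ independent entries \cite{Si85}, and the resulting model makes sense for every $\beta>0$ \cite{DE02}; see \cite{KN04,ES08} for truncations. These models led to the edge limits for general $\beta$ \cite{RRV11}. For $M\ge2$, successive QR factorizations only make the factors triangular, leaving $\mathcal O(Mn^2)$ random entries in the square case. We show that $\mathcal O(Mn)$ suffice. If the real coordinates of the $G_j$ are independent $N(0,\frac12)$ variables, then $Y^*Y$ has the same eigenvalue distribution as
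\begin{equation}\label{eq:model}
X=LU_M\cdots U_1,\quad
L=\begin{bmatrix}1\\ \ell_1&1\\ &\ddots&\ddots\\ &&\ell_{n-1}&1\end{bmatrix},\quad
U_j=\begin{bmatrix}u_{1j}&1\\ &u_{2j}&\ddots\\ &&\ddots&1\\ &&&u_{nj}\end{bmatrix}.
\end{equation}
The entries are independent, with $\ell_i\sim\Gam(\theta(n-i))$ and $u_{ij}\sim\Gam(a_j-\theta(i-1))$, where $a_j=\theta n_j$ and $\Gam(c)$ has density proportional to $u^{c-1}e^{-u}$.

Earlier work on products relies on other tools. For $\beta=2$ the singular values form a determinantal process \cite{AIK13,KKS16}. With this structure, Akemann, Burda, and Kieburg \cite{ABK19} and Liu, Wang, and Wang \cite{LWW23} found a new edge limit when $M/n$ tends to a positive constant, and Ahn \cite{Ah23} extended it to other complex ensembles. For real factors, Hanin and Nica \cite{HN20} determined the law of $\|Yv\|$ for a fixed vector $v$ in this regime, and Hanin and Paouris \cite{HP21} proved Gaussian fluctuations of the Lyapunov exponents when $M$ is much larger than $n$. Gorin and Marcus \cite{GM20} and Ahn \cite{Ah22} define products for general $\beta$ through symmetric functions; Ahn obtains global fluctuations for all $\beta$ and local ones for $\beta=2$. Sparse models for the complex eigenvalues of a single matrix are given in \cite{KK17,MT23}. To our knowledge no sparse model with independent entries was known for \eqref{eq:Y}, and the edge limit for proportional $M$ and $n$ was open for $\beta\ne2$. We settle both questions.

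Our use of rank-one steps is partly inspired by the polynomial eigensolver of Aurentz, Mach, Robol, Vandebril, and Watkins \cite{AMRVW}. They split a block companion matrix into scalar companion matrices, never multiply the factors, and iterate by chasing a local transformation through them. We split the passage from size $n$ to size $n-1$ into $M+1$ scalar companion steps, each of which is a rank-one change of the spectrum. A chase through the factors then determines the law of each step.

Several ingredients have deterministic or probabilistic precursors. Recurrences of the kind we use, with deterministic coefficients, define branched continued fractions for hypergeometric series \cite{PSZ23}. Our chase acts on these coefficients as the discrete hungry Lotka--Volterra map \cite{Bo88,Su96,FIIN09}. The relation between product measures and Toda-type flows is familiar for $M=1$ \cite{Sp20}, as is the construction of $\beta$-ensembles by rank-one steps \cite{An91,FR05}. The upper bidiagonal factors are transfer matrices of the strict-weak and Beta polymers \cite{CSS15,BC17,Ko22}.

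Section~\ref{sec:factor} collects the moments of \eqref{eq:Y} and introduces the factored model. Section~\ref{sec:chase} describes the chase. Section~\ref{sec:law} derives the law of the spectrum and states the two model theorems. The edge limit is proved in Section~\ref{sec:edge}.

\section{Factoring random products}\label{sec:factor}

We will identify distributions through their Jack moments. We first compute these for the dense product, and then set up the sparse one.

\subsection{Products and their moments}

Fix $\theta>0$. Let $P_\lambda$ be the monic Jack polynomial with parameter $1/\theta$, and let $l(\lambda)$ be the number of parts of the partition $\lambda$. Put
\[
[a]_\lambda=\prod_{i}\prod_{r=0}^{\lambda_i-1}\bigl(a-\theta(i-1)+r\bigr).
\]
We use the following facts from \cite[Section VI.10]{Ma95}. The $P_\lambda$ with $l(\lambda)\le n$ form a homogeneous basis of the symmetric polynomials in $n$ variables. Their values do not change when zero variables are appended, and $P_\lambda$ vanishes in fewer than $l(\lambda)$ variables. In $n$ variables,
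\begin{equation}\label{eq:jack}
P_{(1)}=\sum_i x_i,\qquad P_{\lambda+1^n}=x_1\cdots x_nP_\lambda,\qquad P_\lambda(1^n)=[n\theta]_\lambda/h_\lambda,
\end{equation}
where $h_\lambda>0$ does not depend on $n$. For a matrix $A$, $P_\lambda(A)$ is the value at its eigenvalues.

\begin{lemma}\label{lem:dense}
Let $\beta\in\{1,2,4\}$. Let $G_j$ in \eqref{eq:Y} be the leading $n_j\times n_{j-1}$ block of a Haar unitary matrix of order $N_j$ over $\mathbb F$. Then, for $l(\lambda)\le n$,
\[
\E P_\lambda(Y^*Y)=P_\lambda(1^n)\prod_{j=1}^M\frac{[\theta n_j]_\lambda}{[\theta N_j]_\lambda}.
\]
\end{lemma}
\begin{proof}
For positive semidefinite $A,B$ and a Haar matrix $Q$ of order $N$, the product formula for zonal polynomials \cite[Chapter XI]{FK94} reads $\E P_\lambda(AQBQ^*)=P_\lambda(A)P_\lambda(B)/P_\lambda(1^N)$. Put $Y_j=G_j\cdots G_1$ and $Y_0=I_n$. Condition on $Y_{j-1}$, take $A=I_{n_j}\oplus0$ and $B=Y_{j-1}Y_{j-1}^*\oplus0$, and use \eqref{eq:jack}.
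\end{proof}

The second tool describes a random rank-one step. A Dirichlet coordinate with parameter zero is understood to vanish.

\begin{lemma}\label{lem:step}
Let $x_1,\dots,x_n$ be given, put $x_0=0$, and let $a\ge n\theta$. Let $(w_0,\dots,w_n)$ be Dirichlet distributed with parameters $(a-n\theta,\theta,\dots,\theta)$, and define $\tilde x$ by
\[
\prod_{i=1}^n(1-t\tilde x_i)=\prod_{i=1}^n(1-tx_i)\,\sum_{i=0}^n\frac{w_i}{1-tx_i}.
\]
Then $\E P_\lambda(\tilde x)=P_\lambda(x)\,[a-\theta]_\lambda/[a]_\lambda$ for $l(\lambda)\le n$.
\end{lemma}
\begin{proof}
Take distinct real $x_1,\dots,x_N$ and Dirichlet weights with all $N$ parameters equal to $\theta$. The $N-1$ zeros of $\sum_i w_i/(z-x_i)$ have the Dixon--Anderson density \cite{An91}. By the integral formula of Okounkov and Olshanski \cite{OO97}, the mean of $P_\lambda$ under this density is $P_\lambda(x)P_\lambda(1^{N-1})/P_\lambda(1^N)$. This is a polynomial identity in $x$, so we may set $x_{n+1}=\dots=x_N=0$. Merging the corresponding weights proves the claim for $a=N\theta$ and every integer $N>n$. Both sides of the claim are rational in $a$, because Dirichlet moments are.
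\end{proof}

\subsection{Bidiagonal factorization}

It is convenient to list the entries of all factors in one sequence. Let $m\ge M$, and let $p_1,\dots,p_m$ and $q_0,\dots,q_m$ be positive. Define
\begin{equation}\label{eq:alpha}
\alpha_k=q_{k-1}\,p_kp_{k+1}\cdots p_{k+M-1},\qquad 1\le k\le m-M+1,
\end{equation}
and $\alpha_k=0$ for all other integers $k$. Let $D_k=1$ for $k>m-M+1$, and
\begin{equation}\label{eq:rec}
D_k(t)=D_{k+1}(t)-t\,\alpha_kD_{k+M+1}(t).
\end{equation}
Unrolling the recurrence gives
\begin{equation}\label{eq:expand}
D_1(t)=\sum_{r\ge0}(-t)^re_r,\qquad e_r=\sum_{k_{l+1}\ge k_l+M+1}\alpha_{k_1}\cdots\alpha_{k_r}.
\end{equation}
The same holds for $D_k$ with $k_1\ge k$. In particular $D_k$ has degree $d_k=\lfloor(m+2-k)/(M+1)\rfloor$ for $1\le k\le m+2$.

Suppose $m=(M+1)n-1$. For $1\le i\le n$ and $0\le j\le M$, write $p_{ij}$ and $q_{ij}$ for the parameters with index $(M+1)(i-1)+j$. For $j\ge1$ let $B_j$ be upper bidiagonal, with diagonal $p_{1j},\dots,p_{nj}$ and superdiagonal $q_{1j},\dots,q_{n-1,j}$. Let $B_0$ be lower bidiagonal, with diagonal $q_{10},\dots,q_{n0}$ and subdiagonal $p_{20},\dots,p_{n0}$.

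\begin{theorem}[Scalar recurrence]\label{thm:rec}
If $m=(M+1)n-1$, then $\det(I-tB_0B_M\cdots B_1)=D_1(t)$.
\end{theorem}
\begin{proof}
Let $Z$ be indexed by $0,\dots,m$, with nonzero entries $Z_{k,k-1}=p_k$ and $Z_{k,k+M}=q_k$. Group the indices modulo $M+1$. Then $Z$ becomes block cyclic, with $B_j$ in position $(j,j-1)$ and $B_0$ in position $(0,M)$. Hence $\det(I-zZ)=\det(I-z^{M+1}B_0B_M\cdots B_1)$.

Now consider a simple cycle in the graph of $Z$, with smallest vertex $k-1$. It leaves that vertex by jumping to $k+M-1$, and it can descend only by unit steps. After a second jump it would have to revisit the vertex from which it jumped. So its vertices are $k-1,\dots,k+M-1$ and its weight is $\alpha_k$. The cycle expansion of $\det(I-zZ)$ is therefore \eqref{eq:expand} with $t=z^{M+1}$.
\end{proof}

\begin{remark}
Each step of \eqref{eq:rec} multiplies the vector $(D_{k+1},\dots,D_{k+M+1})$ by a scalar companion matrix. Adding one row to all factors is thus a product of $M+1$ companion steps, in analogy with the Frobenius factorization of \cite{AMRVW}. The intermediate stages are the reason for allowing arbitrary $m$.
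\end{remark}

\subsection{Eigenvalues and weights}

The product in Theorem~\ref{thm:rec} is not symmetric, but its spectrum is real. Interlacing for such recurrences is known, and we include the short argument. Write $a\prec b$ if $a<b$ or $a=b=\infty$.

\begin{lemma}\label{lem:interlace}
For $k\ge1$ the zeros of $D_k$ are simple and positive. Denote them by $t^k_1<t^k_2<\cdots$, with $t^k_0=0$ and $t^k_i=\infty$ for $i>\deg D_k$. Then $t^k_i\prec t^{k+1}_i$ and $t_i^{k+M+1}\prec t^k_{i+1}$ for all $i\ge1$.
\end{lemma}
\begin{proof}
We use downward induction on $k$; the claim is trivial for $k>m-M+1$. By the induction hypothesis,
$t_i^{k+1}\prec t_i^{k+M+1}\prec t_{i+1}^{k+1}$.
Since $d_{k+M+1}=d_k-1$, the intervals $(t_{i-1}^{k+M+1},t_i^{k+1})$, $1\le i\le d_k$, are nonempty and disjoint. At the left endpoint, $D_k=D_{k+1}$ has sign $(-1)^{i-1}$. At a finite right endpoint, $D_k=-t\alpha_kD_{k+M+1}$ has sign $(-1)^i$. The right endpoint can be infinite only for $i=d_k$, and then $D_k$ has sign $(-1)^i$ for large $t$. So each interval contains one of the $d_k$ zeros, which gives both inequalities.
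\end{proof}

For general $m$ put $n=d_1=\lfloor(m+1)/(M+1)\rfloor$, $x_i=1/t^1_i$, and $x_0=0$. We call $x_1>\dots>x_n$ the \emph{eigenvalues}, and define the \emph{weights} by
\begin{equation}\label{eq:weights}
\frac{D_2(t)}{D_1(t)}=\sum_{i=0}^n\frac{w_i}{1-tx_i}.
\end{equation}
The weights sum to one, and $w_1,\dots,w_n>0$ by interlacing. The weight $w_0$ vanishes if $M+1$ divides $m+1$. Otherwise $d_2=d_1$, and $w_0>0$ is the ratio of the leading coefficients.

\section{Chasing through the factors}\label{sec:chase}

In this section $p_k\in(0,1)$, $q_k=1-p_k$, and $q_0=1$. We construct a shifted step $p\mapsto p'$ that keeps the eigenvalues and rescales the weights.

Fix $\delta>0$. For $y\in(0,1)^m$ set $y_k=0$ outside $1\le k\le m$, and put
\[
A_k=y_{k+1}\cdots y_{k+M},\qquad C_k=y_ky_{k+1}\cdots y_{k+M}.
\]
Define $p$ and $p'$ by
\begin{equation}\label{eq:chase}
\frac{p_k}{q_k}=\frac{y_k}{1-y_k}\,(1+\delta A_k),\qquad
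\frac{p'_k}{q'_k}=\frac{y_k}{1-y_k}\,(1+\delta A_{k-M-1}),
\end{equation}
where $q_k'=1-p_k'$ and $q_0'=1$. Given $p$, the first relation determines $y_m,y_{m-1},\dots,y_1$ in one sweep, and the second then gives $p'$. Each operation involves at most $M+1$ consecutive parameters, one from each factor.

In the coordinates $\log(p_k/q_k)$, both $y\mapsto p$ and $y\mapsto p'$ are triangular with unit diagonal. Therefore $p\mapsto p'$ is a bijection of $(0,1)^m$ that preserves the measure
\[
\nu(dp)=\prod_{k=1}^m\frac{dp_k}{p_kq_k}.
\]
Solving \eqref{eq:chase} gives
\begin{equation}\label{eq:explicit}
p_k=\frac{y_k(1+\delta A_k)}{1+\delta C_k},\quad q_k=\frac{1-y_k}{1+\delta C_k},\quad
p'_k=\frac{y_k(1+\delta A_{k-M-1})}{1+\delta C_{k-M}},\quad q'_k=\frac{1-y_k}{1+\delta C_{k-M}}.
\end{equation}
Introduce
\begin{equation}\label{eq:v}
v_k=\frac{(1-y_{k-1})A_{k-1}}{1+\delta C_{k-1}},\qquad\text{so that}\qquad 1+\delta v_k=\frac{1+\delta A_{k-1}}{1+\delta C_{k-1}}.
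\end{equation}
Note that $v_k=0$ unless $1\le k\le m-M+1$. Substituting \eqref{eq:explicit} into \eqref{eq:alpha} yields, for all $k$,
\begin{equation}\label{eq:lv}
\alpha_k=v_k\prod_{j=1}^M(1+\delta v_{k+j}),\qquad \alpha'_k=v_k\prod_{j=1}^M(1+\delta v_{k-j}).
\end{equation}

\begin{theorem}[Effect on the spectrum]\label{thm:chase}
The step $p\mapsto p'$ preserves the eigenvalues, and
\begin{equation}\label{eq:wprime}
w'_i=\frac{w_i}{\zeta\,(1+\delta x_i)},\qquad \zeta=\sum_{i=0}^n\frac{w_i}{1+\delta x_i}.
\end{equation}
Moreover, $\prod_k(1+\delta v_k)=\prod_i(1+\delta x_i)$ and $1+\delta v_1=1/\zeta$.
\end{theorem}
\begin{proof}
Put $\pi_k=\prod_{j\ge k}(1+\delta v_j)$ and $f_k=D_k/\pi_k$. By \eqref{eq:lv}, the recurrence \eqref{eq:rec} becomes
\begin{equation}\label{eq:f}
f_k-f_{k+1}=-v_k\,(\delta f_k+tf_{k+M+1}).
\end{equation}
At $t=-\delta$ its solution is $f_k=1$. Hence $D_k(-\delta)=\pi_k$, which proves the last two assertions.

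For $t\ne-\delta$ set $g_k=(\delta f_k+tf_{k+M+1})/(t+\delta)$. Applying \eqref{eq:f} at $k$ and at $k+M+1$ gives
\[
(1+\delta v_k)\,g_k=g_{k+1}-t\,v_{k+M+1}\,g_{k+M+1}.
\]
Multiply by $\pi_{k+1}$ and use \eqref{eq:lv}:
\[
\pi_kg_k=\pi_{k+1}g_{k+1}-t\,\alpha'_{k+M+1}\,\pi_{k+M+1}g_{k+M+1}.
\]
Since $\pi_kg_k=1$ for large $k$, we conclude that $D'_{k+M+1}=\pi_kg_k$ for all $k$. We have $f_k=f_1$ and $\pi_k=\pi_1$ for $k\le1$. So the choices $k=-M$ and $k=1-M$ give
\[
D'_1=D_1,\qquad D'_2=\frac{\delta D_1+tD_2/\zeta}{t+\delta}.
\]
Formula \eqref{eq:wprime} follows from \eqref{eq:weights} and the identity
\[
\frac{\delta}{1+\delta x}+\frac{t}{1-tx}=\frac{t+\delta}{(1+\delta x)(1-tx)}.\qedhere
\]
\end{proof}

\section{Distribution of the spectrum}\label{sec:law}

We now make the parameters random. Section~\ref{sec:weights} uses the chase to find the law of the weights, Section~\ref{sec:remove} deduces the moments of the eigenvalues, and Section~\ref{sec:main} compares them with Lemma~\ref{lem:dense}.

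\begin{definition}\label{def:chain}
Let $m\ge M$, and let $(c_k)_{k\ge0}$ and $(s_k)_{k\ge1}$ satisfy
\[
c_{k+M+1}=c_k-\theta,\qquad s_{k+M}=s_k-\theta,\qquad c_{m+1}=0 .
\]
These data are \emph{admissible} if $0<c_k<s_k$ for $1\le k\le m$. The associated \emph{Beta chain} has independent $p_k\sim\mathrm{Beta}(c_k,s_k-c_k)$, with $q_k=1-p_k$ and $q_0=1$.
\end{definition}

The law of the chain is proportional to $\omega\,\nu$, where $\omega(p)=\prod_kp_k^{c_k}q_k^{s_k-c_k}$. The number $c_0-n\theta=c_{n(M+1)}$ is zero if $M+1$ divides $m+1$, and is positive otherwise. It therefore vanishes exactly when $w_0$ does.

\subsection{Distribution of the weights}\label{sec:weights}

\begin{theorem}[Dirichlet weights]\label{thm:dirichlet}
In a Beta chain, $(w_0,\dots,w_n)$ is independent of the eigenvalues and is Dirichlet distributed with parameters $(c_0-n\theta,\theta,\dots,\theta)$.
\end{theorem}
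\begin{proof}
Insert \eqref{eq:explicit} into $\omega$. The powers of $y_k$ and $1-y_k$ are the same in $\omega(p)$ and $\omega(p')$. For $1\le k\le m-M$, the factor $1+\delta A_k$ has exponent $c_k$ in $\omega(p)$ and $c_{k+M+1}$ in $\omega(p')$; for $k=m-M$ this uses $c_{m+1}=0$. The factor $1+\delta C_k$ has exponents $-s_k$ and $-s_{k+M}$. Finally, $1+\delta A_0$ occurs only in $\omega(p')$, with exponent $c_{M+1}=c_0-\theta$. Since $C_0=0$, formula \eqref{eq:v} and Theorem~\ref{thm:chase} give
\[
\frac{\omega(p)}{\omega(p')}=(1+\delta v_1)^{-c_0}\prod_k(1+\delta v_k)^\theta=\zeta^{c_0}\prod_{i=1}^n(1+\delta x_i)^\theta .
\]
Let $\varpi(w)=w_0^{c_0-n\theta}\prod_{i\ge1}w_i^\theta$, omitting $w_0$ from now on if it vanishes. By \eqref{eq:wprime}, the right-hand side equals $\varpi(w)/\varpi(w')$. As $\nu$ is preserved, the measure $\varpi(w)^{-1}\omega\,\nu$ is invariant under the chase.

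Let $Q_x$ be the conditional law of $w$ given $x$. The chase fixes $x$. Hence, for almost every $x$, the locally finite measure $\varpi^{-1}Q_x$ on the open simplex is invariant under \eqref{eq:wprime} for all rational $\delta>0$. Identify the simplex with the vector space $V$ of vectors $(\log w_i)_i$ modulo constants. Then \eqref{eq:wprime} is translation by $-(\log(1+\delta x_i))_i$.

The translations preserving a locally finite measure form a closed subgroup of $V$. Here that subgroup contains the whole curve obtained for $\delta\ge0$. The curve starts at $0$, so the subgroup contains its linear span. The functions $\delta\mapsto\log(1+\delta x_i)$, $1\le i\le n$, are linearly independent, because their derivatives have distinct poles. So the span is $V$, and $\varpi^{-1}Q_x$ is a multiple of Lebesgue measure on $V$. On the simplex this measure has density proportional to $\prod_iw_i^{-1}$. Thus $Q_x$ is the stated Dirichlet law, whatever $x$ is.
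\end{proof}

\subsection{Removing one parameter at a time}\label{sec:remove}

\begin{theorem}[Moments of a Beta chain]\label{thm:moments}
For $l(\lambda)\le n$,
\begin{equation}\label{eq:moments}
\E P_\lambda(x)=\frac1{h_\lambda}\,\frac{[c_0]_\lambda[c_1]_\lambda\cdots[c_M]_\lambda}{[s_1]_\lambda\cdots[s_M]_\lambda}.
\end{equation}
\end{theorem}
\begin{proof}
We have $c_0\ge n\theta$, and $s_j>c_j>(n-1)\theta$ for $1\le j\le M$, so all factors are positive. We use induction on $m+|\lambda|$. The empty partition is trivial. Put $\hat n=d_2=\lfloor m/(M+1)\rfloor$.

Suppose first that $1\le l(\lambda)\le\hat n$. Let $\tilde x$ be the reciprocal zeros of $D_2$. By Theorem~\ref{thm:dirichlet} and Lemma~\ref{lem:step},
\begin{equation}\label{eq:down}
\E P_\lambda(\tilde x)=\frac{[c_0-\theta]_\lambda}{[c_0]_\lambda}\,\E P_\lambda(x).
\end{equation}
The variables $p_2,\dots,p_m$ form a Beta chain of length $m-1\ge M$ with data $\hat c_k=c_{k+1}$ and $\hat s_k=s_{k+1}$. We mark its quantities with hats. Since $\alpha_2=q_1\hat\alpha_1$ and $\alpha_{k+1}=\hat\alpha_k$ for $k\ge2$,
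\[
D_2=q_1\hat D_1+p_1\hat D_2=\hat D_1\cdot\Bigl(q_1+p_1\hat w_0+\sum_{i=1}^{\hat n}\frac{p_1\hat w_i}{1-t\hat x_i}\Bigr).
\]
By Theorem~\ref{thm:dirichlet}, $\hat w$ is independent of $\hat x$, and its Dirichlet parameters sum to $c_1$. The variable $p_1\sim\mathrm{Beta}(c_1,s_1-c_1)$ is independent of $(\hat x,\hat w)$. So $(q_1+p_1\hat w_0,p_1\hat w_1,\dots,p_1\hat w_{\hat n})$ is Dirichlet with parameters $(s_1-\hat n\theta,\theta,\dots,\theta)$, independently of $\hat x$. Lemma~\ref{lem:step} now gives
\begin{equation}\label{eq:down2}
\E P_\lambda(\tilde x)=\frac{[s_1-\theta]_\lambda}{[s_1]_\lambda}\,\E P_\lambda(\hat x).
\end{equation}
Equate \eqref{eq:down} and \eqref{eq:down2}, and insert the induction hypothesis for $\hat x$. The positive factors $[c_{M+1}]_\lambda=[c_0-\theta]_\lambda$ and $[s_{M+1}]_\lambda=[s_1-\theta]_\lambda$ cancel, and \eqref{eq:moments} follows.

It remains to treat $l(\lambda)=n>\hat n$. Then $m+1=n(M+1)$ and $c_0=n\theta$. The sum defining $e_n$ has a single term,
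\[
x_1\cdots x_n=e_n=\prod_{M+1\,\nmid\,k}p_k\ \prod_{i=1}^{n-1}q_{i(M+1)},
\]
where $1\le k\le m$. We have $s_{i(M+1)}-c_{i(M+1)}=s_{i(M+1)}-(n-i)\theta=s_{Mn+i}$. Therefore
\[
\E e_n=\frac{\prod_{M+1\,\nmid\,k}c_k\ \prod_{i=1}^{n-1}s_{Mn+i}}{s_1s_2\cdots s_m}=\prod_{j=1}^M\frac{[c_j]_{1^n}}{[s_j]_{1^n}}.
\]
Weighting the law by $e_n/\E e_n$ produces another Beta chain of length $m$. In it every $s_k$ is increased by one, and so is every $c_k$ with $M+1\nmid k$. Write $\lambda=\mu+1^n$, so that $P_\lambda=e_nP_\mu$, and apply the induction hypothesis to $\mu$ and the weighted chain. This gives \eqref{eq:moments}, because $[a]_\lambda=[a]_{1^n}[a+1]_\mu$ and $[n\theta]_\lambda/h_\lambda=[n\theta]_\mu/h_\mu$ by \eqref{eq:jack}.
\end{proof}

\subsection{Main distribution results}\label{sec:main}

Given $n$, numbers $a_j>(n-1)\theta$, and numbers $b_j$, choose
\begin{equation}\label{eq:data}
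m=(M+1)n-1,\qquad c_0=n\theta,\qquad c_j=a_j,\qquad s_j=b_j\qquad(1\le j\le M).
\end{equation}
Put $a_*=\max(n\theta,a_1,\dots,a_M)$. Then $c_k\le a_*-\theta(k-M)/(M+1)$ and $s_k\ge\min_jb_j-\theta(k-1)/M$. Subtracting and using $k\le m$, we see that the data are admissible whenever
\begin{equation}\label{eq:suff}
\min_jb_j-a_*>\theta\,(n+M-2)/M .
\end{equation}

\begin{theorem}[Products of truncated Haar matrices]\label{thm:beta}
Let $\theta>0$ and let the data \eqref{eq:data} be admissible. For the Beta chain and $l(\lambda)\le n$,
\begin{equation}\label{eq:betamom}
\E P_\lambda(B_0B_M\cdots B_1)=P_\lambda(1^n)\prod_{j=1}^M\frac{[a_j]_\lambda}{[b_j]_\lambda}.
\end{equation}
If $\beta\in\{1,2,4\}$, $a_j=\theta n_j$, and $b_j=\theta N_j$, then the eigenvalues of $B_0B_M\cdots B_1$ have the same joint law as those of $Y^*Y$ in Lemma~\ref{lem:dense}.
\end{theorem}
\begin{proof}
The first claim combines Theorems~\ref{thm:rec} and~\ref{thm:moments}. By Lemma~\ref{lem:dense}, all symmetric polynomials then have the same mean in the two ensembles. The coefficients of the two characteristic polynomials are bounded and have the same mixed moments, so they have the same law.
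\end{proof}

\begin{theorem}[Products of Gaussian matrices]\label{thm:gamma}
Let $\theta>0$ and $a_j>(n-1)\theta$. The matrix $X$ in \eqref{eq:model} has simple positive eigenvalues, and for $l(\lambda)\le n$,
\begin{equation}\label{eq:gammamom}
\E P_\lambda(X)=P_\lambda(1^n)\prod_{j=1}^M[a_j]_\lambda .
\end{equation}
Let $\beta\in\{1,2,4\}$ and $a_j=\theta n_j$, and let the real coordinates of the $G_j$ in \eqref{eq:Y} be independent $N(0,\frac12)$ variables. Then $X$ and $Y^*Y$ have the same joint eigenvalue law.
\end{theorem}
\begin{proof}
The matrix $X$ is the product of Theorem~\ref{thm:rec} with all $q_k=1$ and independent $p_k=\gamma_k\sim\Gam(c_k)$. So Lemma~\ref{lem:interlace} applies.

Take $b_1=\dots=b_M=b=\theta N$ in Theorem~\ref{thm:beta} and let $N\to\infty$. Condition \eqref{eq:suff} eventually holds. The pairs $(bp_k,q_k)$ converge to $(\gamma_k,1)$, in law and with all moments. By \eqref{eq:alpha} and \eqref{eq:expand}, the coefficients of the characteristic polynomial of $b^MB_0B_M\cdots B_1$ converge in the same sense to those of $X$. Thus \eqref{eq:betamom} gives \eqref{eq:gammamom}.

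A fixed block of a Haar matrix of order $N$, multiplied by $\sqrt{\theta N}$, converges in law to a Gaussian matrix with the stated normalization. So the equality in law of Theorem~\ref{thm:beta} passes to the limit.
\end{proof}

For other values of $\beta$, multiplicativity of $\E P_\lambda/P_\lambda(1^n)$ is the rule by which products are defined in \cite{GM20}. Theorems~\ref{thm:beta} and~\ref{thm:gamma} therefore give matrix realizations of these products. For $M=1$ they reduce to the Jacobi and Laguerre models of \cite{KN04,DE02}.

\begin{example}
Take $n=M=2$. The variables $\gamma_1,\dots,\gamma_5$ have parameters $a_1$, $a_2$, $\theta$, $a_1-\theta$, $a_2-\theta$, and
\[
\det X=\gamma_1\gamma_2\gamma_4\gamma_5,\qquad \tr X=\gamma_1\gamma_2+\gamma_2\gamma_3+\gamma_3\gamma_4+\gamma_4\gamma_5 .
\]
Direct expansion gives $\E\tr X=2a_1a_2$ and
\[
\E(\tr X)^2=2a_1a_2\bigl((a_1+1)(a_2+1)+a_1a_2+\theta\bigr).
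\]
For two real $2\times2$ factors we have $a_1=a_2=1$ and $\theta=\frac12$, so the second moment is $11$. On the dense side put $H=2G_1G_1^T$. Conditioning on $H$ gives
\[
\E\|G_2G_1\|_F^4=\tfrac1{16}\,\E\bigl(4(\tr H)^2+4\tr H^2\bigr)=\tfrac1{16}(96+80)=11 .
\]
\end{example}

\begin{remark}
The model can be sampled and used without forming the product. The list $D_1(t),D_{M+2}(t),\dots,D_{n(M+1)+1}(t)=1$ costs $\mathcal O(Mn)$ operations by \eqref{eq:rec}, once the $\alpha_k$ are computed as sliding products. If $t>0$ and no member vanishes, Lemma~\ref{lem:interlace} shows that the number of sign changes equals the number of eigenvalues above $1/t$. A bisection step thus costs $\mathcal O(Mn)$, whereas forming a square dense product costs $\mathcal O(Mn^3)$. These are operation counts in exact arithmetic.
\end{remark}

\section{Largest singular values of long products}\label{sec:edge}

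We now let the number of factors grow with their size. The sum \eqref{eq:expand} has positive terms, and each term is a product of independent factors. This makes it possible to pass to the limit directly.

Fix $\beta>0$ and $\tau>0$. Let $W$ be a standard Brownian motion on $[0,\infty)$, and define
\[
\rho(z)=\exp\Bigl(\sqrt{2/\beta}\,\bigl(W(z+\tau)-W(z)\bigr)-\tau/\beta-z\Bigr),
\]
\begin{equation}\label{eq:limit}
\mathcal D(t)=\sum_{r\ge0}(-t)^r\varepsilon_r,\qquad
\varepsilon_r=\int_{z_1\ge0,\ z_{l+1}\ge z_l+\tau}\rho(z_1)\cdots\rho(z_r)\,dz,\qquad\varepsilon_0=1 .
\end{equation}

\begin{lemma}\label{lem:entire}
Almost surely, $\mathcal D$ is an entire function of order zero with infinitely many zeros.
\end{lemma}
\begin{proof}
The factors in the integrand depend on disjoint increments of $W$, and $\E\rho(z)=e^{-z}$. Hence $\E\varepsilon_r=e^{-\tau r(r-1)/2}/r!$. By Markov's inequality and the Borel--Cantelli lemma, $\varepsilon_r\le e^{-\tau r(r-1)/2}$ for all large $r$. So $\mathcal D$ is entire of order zero. It is not a polynomial, since every $\varepsilon_r$ is positive. Hadamard's factorization theorem gives infinitely many zeros.
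\end{proof}

\begin{theorem}[Edge limit]\label{thm:edge}
Let $n\to\infty$, and let $M$ and $n_1,\dots,n_M\ge n$ depend on $n$ in such a way that $\sum_{j=1}^M1/n_j\to\tau$. Let $x_1>x_2>\cdots$ be the eigenvalues of \eqref{eq:model} with $a_j=\theta n_j$. For $\beta=1,2,4$ these are, in law, the squared singular values of the Gaussian product \eqref{eq:Y}.

Almost surely the zeros of $\mathcal D$ are real and positive. Denote their reciprocals, with multiplicity, by $\chi_1\ge\chi_2\ge\cdots>0$. Then for each fixed $r$,
\[
\frac{(x_1,\dots,x_r)}{n\,a_1\cdots a_M}\ \longrightarrow\ (\chi_1,\dots,\chi_r)\qquad\text{in distribution.}
\]
\end{theorem}
\begin{proof}
Rescale by writing $\alpha_{ij}=\alpha_k/(na_1\cdots a_M)$ for $k=(M+1)(i-1)+j+1$ and $0\le j\le M$. We call $i$ the row of $\alpha_{ij}$. Let $e_r$ now denote the sum \eqref{eq:expand} for the rescaled coefficients, and let $e_r^{(K)}$ be its part that uses only rows $i\le K$. Put
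\[
\sigma_j=\sum_{l\le j}\frac1{n_l},\qquad S_i(j)=\sum_{l\le j}\log\frac{u_{il}}{a_l}.
\]
By \eqref{eq:alpha}, for $i<n$ and $1\le j\le M$,
\begin{equation}\label{eq:aij}
\alpha_{i0}=\frac{e^{S_i(M)}}{n},\qquad
\alpha_{ij}=\frac{\ell_i}{\theta n}\,\frac1{n_j}\,\exp\bigl(S_i(M)-S_i(j)+S_{i+1}(j-1)\bigr).
\end{equation}

\emph{Finitely many rows.} Fix $K$. For fixed $i$, the standard expansions of the polygamma functions show that $\log(u_{il}/a_l)$ has mean $-(i-1+1/\beta)/n_l$ and variance $2/(\beta n_l)$, up to errors $\mathcal O(n_l^{-2})$. Its fourth central moment is $\mathcal O(n_l^{-2})$. Moreover $\sum_ln_l^{-2}\le\sigma_M/n\to0$.

The rows are independent. By the invariance principle for triangular arrays, the walks $S_1,\dots,S_{K+1}$, with $S_i(j)$ placed at time $\tau\sigma_j/\sigma_M$, converge jointly in law to
\[
\xi_i(s)=\sqrt{2/\beta}\,\bigl(W((i-1)\tau+s)-W((i-1)\tau)\bigr)-(i-1+1/\beta)s,\qquad0\le s\le\tau .
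\]
Also $\ell_i/(\theta n)\to1$. By Skorokhod's representation we may assume that these convergences are almost sure and uniform. For $z=(i-1)\tau+s$ we have
\[
\xi_i(\tau)-\xi_i(s)+\xi_{i+1}(s)=\log\rho(z).
\]
Let $\mu_n$ be the measure that puts mass $\alpha_{ij}$ at $z_{ij}=(i-1)\tau+\tau\sigma_j/\sigma_M$, for $i\le K$ and $0\le j\le M$. By \eqref{eq:aij} and convergence of Riemann sums, $\mu_n$ converges weakly to $\rho(z)\,dz$ on $[0,K\tau]$.

The index of $(i',j')$ exceeds that of $(i,j)$ by at least $M+1$ exactly when $i'\ge i+2$, or $i'=i+1$ and $j'\ge j$. This condition implies $z_{i'j'}\ge z_{ij}+\tau$, and it is implied by $z_{i'j'}>z_{ij}+\tau$. So $e_r^{(K)}$ lies between the $\mu_n^{\otimes r}$-measures of the open set $\{z_{l+1}>z_l+\tau\}$ and of its closure. The boundary is null for the limiting measure. Hence, jointly in $r$, $e_r^{(K)}$ converges to the integral \eqref{eq:limit} restricted to $z_r\le K\tau$. These integrals increase to $\varepsilon_r$ as $K\to\infty$.

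\emph{The remaining rows.} For $K<n$, the coefficients in rows $i>K$ belong to the model of size $n-K$ with parameters $a_j-\theta K$. By \eqref{eq:gammamom} with $\lambda=(1)$,
\[
\sum_{i>K}\sum_j\E\alpha_{ij}=\Bigl(1-\frac Kn\Bigr)\prod_{j=1}^M\Bigl(1-\frac K{n_j}\Bigr)\le e^{-K\sigma_M},
\]
and for $K=0$ the sum is one. The factors of a term of $e_r$ involve disjoint sets of the variables $\gamma_k$, so they are independent. Consequently
\begin{equation}\label{eq:tails}
\E e_r\le\frac1{r!},\qquad 0\le\E\bigl(e_r-e_r^{(K)}\bigr)\le\frac{e^{-K\sigma_M}}{(r-1)!}.
\end{equation}
The second bound lets us take $K\to\infty$ after $n\to\infty$ \cite[Theorem 3.2]{Bi99}. So $(e_1,\dots,e_r)$ converges in law to $(\varepsilon_1,\dots,\varepsilon_r)$ for every $r$.

\emph{The zeros.} The first bound in \eqref{eq:tails} controls the tail of $\sum_r(-t)^re_r$ on compact sets, uniformly in $n$. Thus the polynomial $\prod_i\bigl(1-tx_i/(na_1\cdots a_M)\bigr)$ converges in law to $\mathcal D$, in the topology of locally uniform convergence. Use Skorokhod's representation once more. Since $\mathcal D(0)=1$, Hurwitz's theorem shows that the zeros of $\mathcal D$ are positive and that they are the limits, with multiplicity, of the zeros of these polynomials. By Lemma~\ref{lem:entire} there are infinitely many, so the $r$ smallest zeros converge.
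\end{proof}

\begin{remark}
For square factors the hypothesis reads $M/n\to\tau$. For $\beta=2$, Theorem~\ref{thm:edge} gives a Brownian description of the determinantal edge limit of \cite{ABK19,LWW23}. The mean of $\mathcal D$ does not depend on $\beta$: it is the deformed exponential function $\sum_r(-t)^re^{-\tau r(r-1)/2}/r!$.
\end{remark}

\section{Conclusions}

The squared singular values of a product of Gaussian matrices are distributed as the eigenvalues of a product of independent bidiagonal matrices. The model exists for all $\beta>0$, and it gives the limit of the largest singular values for proportional depth and width, including for real factors. For truncated Haar factors the model needs the admissibility condition of Definition~\ref{def:chain}, and we make no claim outside that range. The identities concern a product of fixed length, not the joint law of its partial products. Bulk and hard edge limits, and the soft edge for $M/n\to0$, are not treated here.

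\end{document}
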